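# The light ray transform in arbitrary static Lorentzian geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the light ray transform on compactly supported functions and symmetric tensors is injective, up to its natural gauge, on every smooth static globally hyperbolic spacetime of dimension at least $1+3$ with a non-compact Cauchy surface. There is no assumption of analyticity, convexity, non-trapping or absence of conjugate points, and the geodesic ray transform of the spatial part need not be injective. The proof rests on a local uniqueness theorem for the transport equation across null-convex timelike hypersurfaces transversal to the Killing field.

## 1. Introduction

Let $(\mathcal N,\bar g)$ be a smooth connected globally hyperbolic Lorentzian manifold of dimension $1+n$, and let $\mathcal S^m$ be its bundle of symmetric $m$-tensors. The light ray transform of $\alpha\in C_c^\infty(\mathcal N;\mathcal S^m)$ along a maximal null geodesic $\beta$ is
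$$\mathcal L_\beta\alpha=\int\alpha(\beta(s),\dot\beta(s))\,ds .$$
It annihilates the tensors
$$\alpha=\bar d^sT+U\bar g,\qquad T\in C_c^\infty(\mathcal N;\mathcal S^{m-1}),\quad U\in C_c^\infty(\mathcal N;\mathcal S^{m-2}), \tag{1}$$
where $\bar d^s$ is the symmetrized covariant derivative. Tensors of negative rank are zero. We ask whether (1) describes the whole kernel.

### 1.1. The global results

The spacetime is *static* if it has the form $\mathbb R\times N$, with a metric $-\kappa(x)dt^2+g(x)$ and Cauchy surfaces $\{t\}\times N$.

**Theorem 1.** *Let $(\mathcal N,\bar g)$ be static and globally hyperbolic, with $n\ge3$ and $N$ non-compact. If $\alpha\in C_c^\infty(\mathcal N;\mathcal S^m)$ and $\mathcal L_\beta\alpha=0$ for all $\beta$, then $\alpha$ has the form (1). In particular, $\mathcal L$ is injective on functions.*

Non-compactness cannot be omitted. If $N$ is closed and $\kappa=1$, then $\chi'(t)$ lies in the kernel for every $\chi\in C_c^\infty(\mathbb R)$.

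**Theorem 2.** *Let $M$ be any compact connected manifold of dimension $n\geq3$ with non-empty boundary, and give $\mathcal M=\mathbb R\times M$ a static metric. Let $\alpha$ be smooth and compactly supported in the interior of $\mathcal M$. If $\mathcal L_\beta\alpha=0$ for all maximal null geodesics in $\mathcal M$, then $\alpha=\bar d^sT+U\bar g$, where $T$ and $U$ are smooth, compactly supported and vanish on $\partial\mathcal M$.*

Feizmohammadi, Ilmavirta and Oksanen obtained this conclusion under the hypothesis that the geodesic ray transform of $M$ is solenoidally injective [FIO, Theorem 2]. That hypothesis can fail. On a round sphere with a small cap removed, every odd function supported near the equator has vanishing geodesic ray transform.

### 1.2. The local result

Let $X=\partial_t+X_g$ on $\mathbb R\times SN$, where $X_g$ is the geodesic vector field. A function has *degree at most $m$* if on each fibre it is the restriction of a polynomial of degree at most $m$. Degree at most $-1$ means that it vanishes.

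**Theorem 3.** *Let $n\ge3$, and let $\psi$ be smooth near $x_0\in N$, with*
$$|\nabla\psi(x_0)|>1,\qquad \nabla^2\psi(v,v)>0\ \text{ for all } v\in S_{x_0}N \text{ with } d\psi(v)=1. \tag{2}$$
*Let $u(t,x,v)$ be smooth for $(t,x)$ near $(\psi(x_0),x_0)$ and $v\in S_xN$. Suppose that $u=0$ for $t<\psi(x)$ and that $f=Xu$ has degree at most $m$. Then $u$ has degree at most $m-1$ near $(\psi(x_0),x_0)$.*

Our argument does not cover $n=2$, or stationary metrics that are not static.

### 1.3. Previous literature

Stefanov proved injectivity in Minkowski space [S1] and support theorems for analytic metrics [S2]. Spacelike singularities are recovered in [LOSU], and the instability caused by timelike ones is quantified in [BMO].

For smooth metrics, the injectivity results known to us reduce the problem to a ray transform on the spatial part. This is the method of [FIKO] and [FIO], and of Oksanen, Paternain and Sarkkinen [OPS], who use a finite degree property of the transport equation. The spatial transform is injective under a convex foliation [UV] and, by recent work, on simple manifolds [TT] and non-trapping surfaces with convex boundary [TT, LR]. Theorems 1 and 2 require no information about the spatial transform.

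Several ideas in the proof come from elsewhere.

- The raising and lowering operators are those of Guillemin and Kazhdan [GK].
- Complexifying the direction variable is the twistor viewpoint of [BP], also used in [LR].
- Carleman weights depending on the angular degree appear in [PS]. Our weights are modelled on the convexity estimates of [EKPV].
- Smoothing in a variable in which the coefficients are analytic goes back to Tataru [T] and Robbiano–Zuily [RZ]. We use iterated box convolutions as in [H, Section 1.3].

### 1.4. Outline of the paper

Section 2 contains preliminaries. In Section 3 we show that $u$, after smoothing in time, is approximately analytic in the direction variable near a light ray tangent to $\{t=\psi\}$. Section 4 turns this into a power series that approximately solves the transport equation along complexified great circles. Section 5 proves a Carleman estimate for such series. In Section 6 we continue the series to the boundary of its disc, where it must agree with $u$. This gives Theorem 3. Section 7 proves Theorems 1 and 2.

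## 2. Preliminaries

### 2.1. A touching hypersurface

**Lemma 1.** *Let $(N,g)$ be complete and connected. Let $K\subset\mathbb R\times N$ be compact and non-empty, with projection different from $N$. Then there are $(t_0,x_0)\in K$ and $\psi$ satisfying (2) such that $t_0=\psi(x_0)$ and $t\ge\psi(x)$ on $K$ near $(t_0,x_0)$.*

*Proof.* Take $z$ outside the projection of $K$, and put $\varphi(r)=r-\Lambda^{-1}e^{-\Lambda r}$. Let $(t_0,x_0)$ minimize $t+\varphi(d(x,z))$ on $K$. Let $z'$ lie on a minimizing geodesic from $x_0$ to $z$, at a small distance from $x_0$ that depends only on $K$ and $z$.

The function $\tilde d=d(\cdot,z')+d(z',z)$ is smooth near $x_0$ and dominates $d(\cdot,z)$, with equality at $x_0$. Also $|\nabla^2\tilde d(x_0)|\le C$, independently of $\Lambda$. Put
$$\psi=t_0+\varphi(\tilde d(x_0))-\varphi(\tilde d).$$
Then $t\geq\psi$ on $K$, and $|\nabla\psi|=\varphi'\in(1,2]$.

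If $|v|=1$ and $d\psi(v)=1$, the part of $v$ orthogonal to $\nabla\tilde d$ has squared length $1-\varphi'^{-2}$. Since $\varphi''=-\Lambda(\varphi'-1)$, we get
$$\nabla^2\psi(v,v)\ge(\varphi'-1)(\Lambda/4-2C).$$
Take $\Lambda>8C$. ∎

### 2.2. Frames

Until the end of Section 6 we are in the setting of Theorem 3. We may assume that $u$ is real and $\psi(x_0)=0$. Fix $v_0\in S_{x_0}N$ with $d\psi(v_0)=1$. By (2), near $(0,x_0)$ every critical point of $t-\psi$ along a light ray is a strict maximum. Hence
$$\text{the superlevel sets of } t-\psi \text{ meet short light rays in intervals.}\tag{3}$$

Let $\mathcal Y$ be the product of $\mathbb R$ with the orthonormal frame bundle. Its points are $z=(t,x,e_1,\dots,e_n)$. Let $H_i$ be the standard horizontal fields, and let $V_{il}$ rotate $e_i$ towards $e_l$. Put $D=V_{12}$ and $L_\pm=\partial_t\pm H_1$. These fields preserve the natural measure, and
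$$[D,H_1]=H_2,\qquad [D,H_2]=-H_1,\qquad [H_1,H_2]=\sum R_{il}V_{il},$$
where the $R_{il}$ are curvature components.

We regard $u$ as a function on $\mathcal Y$ by taking $v=e_1$, so that $L_+u=f$. We write $\|w\|_{1,\mathcal O}$ for the sum of the $L^2(\mathcal O)$ norms of $w$, $\partial_tw$, $H_1w$, $H_2w$ and all $V_{il}w$. The imaginary unit is $\iota$.

There will be a small scale $\ell$, which is fixed first, and a parameter $h\to0$ with $1/h\in\mathbb N$. Constants $C,c$ are independent of both. Constants $C_\ell,c_\ell$ are independent of $h$.

### 2.3. Smoothing in time

Convolution in $t$ with a probability measure on a short interval $[0,d]$ preserves the hypotheses of Theorem 3. The derivative of the uniform probability measure on $[0,d]$ has total variation $2/d$. Thus a convolution $\sigma$ of uniform measures with widths $d_0,d_1,\dots$ satisfies
$$\|\partial_t^r\sigma\|\le\prod_{i<r}(2/d_i)\tag{4}$$
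whenever there are at least $r$ factors.

## 3. Analyticity in the direction variable

For $z\in\mathcal Y$, let $(x^0,v^0)\in SN$ be the position at time zero of the light ray through $(t,x)$ with direction $e_1$. For $|t|\le\ell$ define
$$\Psi_0=1-\frac{\psi(x^0)^2}{c^2\ell^4}-\frac{\operatorname{dist}((x^0,v^0),(x_0,v_0))^2}{c^2\ell^2},\qquad \Psi=e^{t^2/2\ell^2}\max(\Psi_0,0).$$
Then $L_+\Psi_0=0$. By (2) and Taylor's formula, if $c$ is small then $t<\psi(x)$ wherever $\Psi_0\ge0$ and $\ell/2\le|t|\le\ell$. So $u$ vanishes there. Put $\mathcal O=\{\Psi_0>1/2,\ |t|<\ell\}$.

**Lemma 2.** *For small $\ell$ there is $j_0$ with the following property. If $u$ is as in Theorem 3 and $\|(\ell^3\partial_t)^iu\|_{C^{j_0+2}}\le B(i+1/h)^i$ for $i\le J$, then*
$$\|D^ju\|_{1,\mathcal O}\le C_\ell B\,\big(C(j+1/h)/\ell\big)^j,\qquad j\le J.$$

*Proof.* **Step 1: an equation.** Let $\pi_j=\prod_{i=-a}^b(D-\iota i)$, where $a+b=j-1$ and $b-a\in\{0,1\}$. Then $\pi_jf=0$ for large $j$.

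The fields $\eta_\pm=\frac12(H_1\mp\iota H_2)$ satisfy $D\eta_\pm=\eta_\pm(D\pm\iota)$. Therefore
$$\pi_jL_+=\big[\partial_t(D+\iota a)(D-\iota b)+\eta_+(D+\iota a)(D+\iota a+\iota)+\eta_-(D-\iota b)(D-\iota b-\iota)\big]\pi_{j-2}.$$
It follows that
$$\big(L_+D^2+jH_2D+\tfrac14j^2L_-+E_j\big)\pi_{j-2}u=0,\tag{5}$$
where $E_j$ is a bounded linear combination of $YD$ and $jY$, with $Y\in\{\partial_t,H_1,H_2\}$.

**Step 2: bookkeeping.** Put $v_j=\Psi^j\pi_{j-2}u$ and
$$\mathsf a=\tfrac\ell jL_+,\quad \mathsf b=\tfrac{\ell^2}jH_2,\quad \mathsf c=\tfrac{\ell^3}jL_-,\quad \mathsf d=\tfrac\ell jD,\quad \mathsf r=\tfrac\ell jV_{il},\quad \mathsf z=\Psi_0^{-1}\ge1.$$
Here $\mathsf r$ stands for any of the vertical fields.

A *coefficient* is a function that is bounded uniformly in $\ell$, together with its derivatives up to a fixed order along the fields $j\mathsf a,\dots,j\mathsf r$. Both $\beta=t/\ell$ and $\Psi_0$ are coefficients. For $\Psi_0$, note that $V_{il}x^0=O(\ell)$ and that each of these fields carries a factor $\ell$.

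Give $\mathsf a$ degree zero and $\mathsf b,\mathsf c,\mathsf d,\mathsf r,\mathsf z$ degree one. We have
$$j[\mathsf d,\mathsf a]=\mathsf b,\qquad j[\mathsf d,\mathsf b]=\tfrac12(\mathsf c-\ell^2\mathsf a),\qquad j[\mathsf d,\mathsf c]=-\ell^2\mathsf b,\qquad[\mathsf a,\mathsf c]=[\mathsf a,\mathsf z]=0.$$
The commutators $j[\mathsf a,\mathsf b]$ and $j[\mathsf c,\mathsf b]$ are $\ell^2$ times sums of terms (coefficient)$\,\mathsf r$. Also $j[\mathsf d,\mathsf r]$ is a sum of such terms, and $j[\mathsf x,\mathsf z]$ is a coefficient times $\mathsf z^2$ for $\mathsf x=\mathsf b,\mathsf c,\mathsf d,\mathsf r$. So each of these commutations gains a factor $1/j$, does not raise the degree, and does not remove a factor $\mathsf z$.

Call a monomial with coefficients *short* if it has degree at most two and contains at most one of $\mathsf a,\mathsf b,\mathsf c,\mathsf r$. Call it *minor* if, in addition, it contains $\mathsf z$ or has degree less than two. Let $\mathcal N'_j$ be the sum of $\|\mathsf c\mathsf dv_j\|$ and of the norms $\|\mathsf z^i\mathsf o\,\mathsf d^lv_j\|$ of degree two with $i\ge1$ and $\mathsf o\in\{1,\mathsf a,\mathsf b,\mathsf c,\mathsf r\}$. Put
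$$\mathcal N_j=\mathcal N_j'+\|\mathsf d^2v_j\|+\|\mathsf a\mathsf d^2v_j\|+\|\mathsf b\mathsf dv_j\|+\sum\|\mathsf r\mathsf dv_j\|.$$
Applied to $v_j$, short monomials are bounded by $C\mathcal N_j$ and minor ones by $C\mathcal N_j'$.

The definition of $\pi_j$ gives $\mathsf zv_j=(j/\ell)(c_1\mathsf d+c_2\mathsf z)v_{j-1}$, with coefficients $c_1,c_2$. Moreover $\mathsf c=2j^{-1}\ell^3\partial_t-\ell^2\mathsf a$. Hence
$$\mathcal N_j'(u)\le\frac C\ell\Big(j\,\mathcal N_{j-1}(u)+\mathcal N_{j-1}(\ell^3\partial_tu)\Big).\tag{6}$$
We now prove that $\mathcal N_j\le C\mathcal N_j'$ for $j\ge j_0(\ell)$. We drop the subscript $j$.

**Step 3: vertical derivatives.** The function $D^ju$ depends on the frame only through $e_1$ and $e_2$, and is a polynomial of degree at most $j$ in $e_2$. The weight $\Psi$ does not depend on $e_2$. So for $i,l\ge2$, the field $V_{il}$ has norm at most $Cj$ on such polynomials in the weighted $L^2$ space.

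For $l\ge3$ we have $V_{2l}u=0$, and $(V_{2l},\pm V_{1l})$ commute with $D$ as $(H_1,H_2)$ do. The computation of Step 1 gives
$$\big(V_{2l}D^2\pm jV_{1l}D-\tfrac14j^2V_{2l}+E_j'\big)\pi_{j-2}u=0,$$
with $E_j'$ built from $V_{1l},V_{2l}$ as $E_j$ is from $H_1,H_2$. These two facts yield
$$\|\mathsf r\mathsf dv\|\le C\|\mathsf d^2v\|+C\mathcal N'+Cj^{-1}\mathcal N.\tag{7}$$

**Step 4: the commutator.** Conjugation by $\Psi^j$ replaces $\mathsf a$ by $\mathsf a-\beta$. It adds a coefficient times $\mathsf z$ to each of $\mathsf b,\mathsf c,\mathsf d$. So (5) gives $\|(A+S)v\|\le C_\ell j^{-1}\mathcal N$, where $A$ is skew, $S$ is symmetric, and
$$A\equiv\mathsf a\mathsf d^2,\qquad S\equiv\mathsf b\mathsf d-\beta\mathsf d^2.$$
The congruences are modulo minor monomials and $j^{-1}$ times short ones, none containing $\mathsf r$.

The operator $j[S,A]$ is a sum of monomials of degree at most four. Each contains either at most two of $\mathsf a,\mathsf b,\mathsf c$ and no $\mathsf r$, or one $\mathsf r$ and none of $\mathsf a,\mathsf b,\mathsf c$. Such a monomial is a sum of products $M^*M'$ with $M,M'$ short. If it contains $\mathsf z$ or has degree less than four, one factor can be taken minor. This applies to every commutator involving a minor term.

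The remaining part of $j[S,A]$ is, up to $O(1/j)$ terms,
$$\mathsf d^4+\mathsf b^2\mathsf d^2-2\beta\,\mathsf b\mathsf d^3+\ell^2\sum(\text{coefficient})\,\mathsf r\mathsf d^3 .$$
Now use $|\beta|\le1/2$ on the support of $v$, and
$$\|(A+S)v\|^2=\|Av\|^2+\|Sv\|^2+([S,A]v,v).$$
We obtain
$$j\|Av\|^2+\tfrac12\|\mathsf d^2v\|^2+\tfrac12\|\mathsf b\mathsf dv\|^2\le(C\ell^2+C_\ell/j)\mathcal N^2+C\mathcal N\mathcal N'.$$
Together with (7), this gives $\mathcal N\le C\mathcal N'$ for small $\ell$ and $j\ge j_0(\ell)$.

**Step 5.** The functions $\partial_t^iu$ satisfy the same hypotheses as $u$. Iterating (6) down to $j_0$ gives the claimed bound with $\pi_j$ in place of $D^j$, since $\Psi\ge1/2$ on $\mathcal O$. By Newton's interpolation formula, $D^j=\sum_{i\le j}c_{ji}\pi_i$ with $|c_{ji}|\le\binom ji j^{j-i}$. The lemma follows. ∎

## 4. A holomorphic approximate solution

### 4.1. Boosted coordinates on great circles

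Let $\lambda$ be a small fixed multiple of $\ell$, chosen in Lemma 4. Put
$$\delta=\lambda^{14/5},\qquad s=\delta/\lambda^2=\lambda^{4/5},\qquad \epsilon=\lambda^{1/10},$$
and define
$$Z_0=\tfrac s2(L_++\lambda^2L_-),\qquad Z_1=\tfrac s2(L_+-\lambda^2L_-),\qquad Z_2=\lambda sH_2 .$$
The Killing field is
$$T:=2\delta\partial_t=(1+\lambda^2)Z_0-(1-\lambda^2)Z_1.\tag{8}$$

Let $u(\theta)=u(t,x,\cos\theta\,e_1+\sin\theta\,e_2)$, and define $f(\theta)$ in the same way. For $l\ge3$,
$$(\partial_t+\cos\theta H_1+\sin\theta H_2)u(\theta)=f(\theta),\quad(\sin\theta V_{1l}-\cos\theta V_{2l})u(\theta)=0,\quad (D-\partial_\theta)u(\theta)=0.\tag{9}$$

Change the angle by $\tan(\theta/2)=\lambda\tan(\vartheta/2)$. Put
$$\zeta=e^{\iota\vartheta},\qquad w=\cos^2(\vartheta/2)+\lambda^2\sin^2(\vartheta/2),\qquad \mathcal U=(\zeta w)^{m-1}u(\theta).$$
Then (9) becomes $P\mathcal U=G$, $Q_l\mathcal U=0$ and $R\,\mathcal U=0$, where
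$$P=Z_0+\cos\vartheta\,Z_1+\sin\vartheta\,Z_2=sw\,\partial_t+p^1H_1+p^2H_2,$$
$$p^1=\tfrac s2\big(1-\lambda^2+(1+\lambda^2)\cos\vartheta\big),\qquad p^2=\lambda s\sin\vartheta,$$
$$Q_l=p^2V_{1l}-p^1V_{2l},\qquad R=D-\lambda^{-1}\big(w\partial_\vartheta-(m-1)(\iota w+w')\big).$$
The source $G=s\zeta^{m-1}w^mf(\theta)$ is a Laurent polynomial in $\zeta$ with exponents in $[-1,2m-1]$. Our goal is to show that $\mathcal U$ has no negative Fourier modes.

### 4.2. A small lens

Use normal coordinates $x=(x^1,x')$ at $x_0$ with $v_0=\partial_1$. Put $y=\frac12(t-d\psi_{x_0}\cdot x)$. By (2) there is $C_1$ such that
$$y+C_1|x'|^2\ge c|x|^2+\tfrac12(t-\psi).$$
Let $b_i=\delta^{-1}Z_iy$ for $i=1,2$, and define
$$\rho=1-\frac{y+C_1|x'|^2}\delta-\frac{b_1^2+b_2^2}{\epsilon^2}-\frac{|e_1-v_0|^2}{\epsilon^2\lambda^2},\qquad\Omega=\{\rho>0,\ t-\psi>-\delta\}.$$
Note that $\rho\le1$ where $t\ge\psi$.

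On $\Omega$ we have $|t|+|x|\le C\sqrt\delta$ and $|t-\psi|\le2\delta$, and also $|b_i|\le C\epsilon$ and $|e_1-v_0|\le C\epsilon\lambda$. Consequently $|\psi(x^0)|\le C\lambda\sqrt\delta$, and $\Omega\subset\mathcal O$ for small $\ell$.

**Lemma 3.** *On $\Omega$ we have $T\rho=-1$ and*
$$|Z_0\rho+1|+|Z_1\rho|+|Z_2\rho|+|Z_iZ_j\rho|\le C\epsilon,\qquad \lambda|V_{1l}\rho|+|V_{2l}\rho|+|D\rho|\le\frac C{\epsilon\lambda}\quad(l\ge3).$$
*There is a frame over $(0,x_0)$ at which $\rho>9/10$.*

*Proof.* In normal coordinates $H_ie_1$, $H_iH_jx$ and $H_1^3x$ are $O(|x|)=O(\lambda^{7/5})$. Also $H_1x'=O(\lambda)$. Writing $Z$ for any of $Z_0,Z_1,Z_2$, we get
$$|Zb_i|+\delta^{-1}|ZZy|\le C\lambda^{1/5},\qquad |ZZb_i|\le C\lambda^{3/5},$$
$$\delta^{-1/2}(|Zx'|+|ZZx'|)\le C\lambda^{2/5},\qquad(\epsilon\lambda)^{-1}(|Ze_1|+|ZZe_1|)\le C\lambda^{1/2}.$$
Together with $\delta^{-1}Z_0y=b_1+L_-y=1+O(\epsilon)$, this proves the first estimate.

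For the second, $b_1$ is a constant plus $\frac12(1+\lambda^{-2})H_1y$, and $b_2=H_2y/\lambda$. In particular $V_{2l}b_1=0$ and $Db_1=O(b_2/\lambda)$.

Finally, since $|\nabla\psi(x_0)|>1$, we can solve $d\psi(e_1)=(1-\lambda^2)/(1+\lambda^2)$ with $e_1-v_0=O(\lambda^2)$. Since $n\ge3$, we can take $e_2$ orthogonal to $e_1$ and to $\nabla\psi(x_0)$. Then $b_1=b_2=0$ and $\rho=1-O(\lambda^2/\epsilon^2)$. ∎

We say that a measure has *delay* $d$ if it is supported in $[0,2\delta d]$. For functions vanishing in $\{t<\psi\}$, convolution with such a measure is bounded by its total variation on $L^2(\Omega\cap\{\rho>r\})$, for each $r\geq 0$.

### 4.3. The series

**Lemma 4.** *Let $\mathcal K\ge1$ be independent of $h$. For small $h$ there are a probability measure $\sigma$ of delay at most $C\lambda^{1/5}\log(\mathcal K+6)$ and a series $a=\sum_{k\ge0}a_k\zeta^k$ with the following properties.*

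1. *The $a_k$ are smooth on $\Omega$, vanish for $t<\psi$, and do not depend on $e_3,\dots,e_n$.*
2. *$\|a_k\|_{1,\Omega}\le e^{2(k+1/h)}$.*
3. *For $k\le(\mathcal K+1)/h$, the $k$-th coefficients of $Pa-\sigma*G$, $Q_la$ and $Ra$ have $L^2(\Omega)$ norm at most $e^{-1/h}$.*

*Proof.* Put $J=\lceil(\mathcal K+4)/h\rceil$. Let $\sigma$ be the convolution of uniform measures of widths $2\ell^3/(i+1/h)$, for $0\le i\le J$. By (4), Lemma 2 applies to $\sigma*u$ with $B=C_\ell$.

Let $u^J(\theta)=\sum_{j\le J}D^j(\sigma*u)\theta^j/j!$. Since $(j+1/h)^j/j!\le e^{j+1/h}$, there is $c$ such that $\|u^J(\theta)\|_{1,\Omega}\le C_\ell e^{1/h}$ for complex $|\theta|\le4c\ell$.

The errors made by $u^J$ in (9), with source $\sigma*f$, obey the same bound in $L^2(\Omega)$. They vanish to order $J$ at $\theta=0$. By the Schwarz lemma they are at most $C_\ell e^{1/h}4^{-J}$ for $|\theta|\le c\ell$.

Take $\lambda=c\ell/10$. Since $\tan(\vartheta/2)=\iota(1-\zeta)/(1+\zeta)$, the disc $|\zeta|\le1/2$ is mapped into $|\theta|\le c\ell$. On this disc $\zeta w$ is holomorphic and has no zeros. Put $a=(\zeta w)^{m-1}u^J$ and apply Cauchy's inequalities. ∎

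## 5. A Carleman estimate

We work in $\ell^2(\mathbb Z;L^2(\Omega))$, where multiplication by $\zeta$ is the shift in $k$. Given $W_0\ge1$ and an increasing convex function $\Gamma\geq0$, both of which may depend on $h$, put
$$W=hk+W_0,\quad F=\frac W{\rho^2},\quad\phi=\Gamma(F),\quad\gamma=\Gamma'(F),\quad \mu=\frac\gamma{\rho^2},\quad\varkappa=\frac{F\Gamma''}{\Gamma'},\quad\mathcal G=\frac{\mu W}{\rho^2}.$$
Define $\|a\|_\phi=\|\mathcal G^{1/2}e^{-\phi/h}a\|$. Let $\|a\|_{1,\phi}$ be the sum of these norms for $a$, $hZ_ia$ and $hV_{il}a$.

Consider a region of pairs $(k,z)$ with $k\geq-1$ and $t\ge\psi$ on which the following hold.

- **(W1)** $F\le C_\ell$ and $\mu\le32$.
- **(W2)** There is a function $\varsigma(F)\in[h^{1/4},C]$ with $|\varsigma'|\le1$, such that $|\Gamma^{(1+r)}|\le C\gamma\varsigma^{-r}$ for $r\le4$ and $\gamma\varsigma^2\ge c_\ell h\log(1/h)$.
- **(W3)** $\varkappa\mu^2\le c_0(\mu^2+\lambda^2)$.
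- **(W4)** A number $\omega\le C_\ell$ satisfies $\displaystyle\omega\ge\frac{C_0\rho}W\Big(\epsilon+\frac{\sqrt\varkappa\,\mu}{\mu^2+\lambda^2}\Big)$.

**Lemma 5.** *There are $c_0,C_0$, independent of $\ell$, such that the following holds for small $\ell$ and $h\le h_0(\ell)$. If $a$ is smooth, is independent of $e_3,\dots,e_n$, and is supported with its shifts $\zeta^{\pm1}a$ in such a region, then*
$$\|a\|_\phi+c_\ell\|a\|_{1,\phi}\le2\omega\|hTa\|_\phi+h^{-1}\big\|e^{-\phi/h}(Pa,Q_la,Ra)\big\|.$$
*The threshold $h_0$ is uniform over weights satisfying (W1)–(W4) with the same constants.*

*Proof.* Put $v=e^{-\phi/h}a$, $\xi_i=-\iota hZ_i$ and $\xi_{il}=-\iota hV_{il}$. Let $\mathbf v$ be the vector with components $\gamma^{1/2}v$, $\gamma^{1/2}\xi_iv$ and $\gamma^{1/2}\xi_{il}v$. Then $\|\mathbf v\|$ is comparable to $\|a\|_{1,\phi}$, with constants depending on $\ell$. Call a quantity *negligible* if it is at most
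$$o(1)\|\mathbf v\|^2+C_\ell\|e^{-\phi/h}(Pa,Q_la,Ra)\|^2\qquad\text{as }h\to0.$$

Our operators are finite sums of terms $c\,\zeta^r$ and $c\,\xi\zeta^r$, with coefficients $c(W,z)$. We identify them with symbols that are trigonometric polynomials in $\vartheta$ and affine in $\xi$. By (W2), moving $\zeta$ or $\xi$ across a coefficient gives an error of relative size $h/\varsigma$. We shall never commute a $Z_i$ with a $V_{il}$.

Let $P_\phi=e^{-\phi/h}hPe^{\phi/h}=A+S$, with $A$ skew and $S$ symmetric. Since $P_\phi^*=-P_{-\phi}$, the operator $S$ is odd in $\phi$ and has coefficients of size $\gamma$. Up to coefficients of size $h\gamma/\varsigma$, the symbol $p$ of $P_\phi$ is obtained by replacing $\vartheta$ with $\Theta=\vartheta+\iota\mu$ and $hZ_i$ with $\iota\xi_i+\phi_i$, where $\phi_i=Z_i\phi$.

Write $\parallel$ and $\perp$ for components along $(\cos\vartheta,\sin\vartheta)$ and $(-\sin\vartheta,\cos\vartheta)$ in the indices $1,2$. Then
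$$\operatorname{Im}p=\xi_0+\cosh\mu\,\xi_\parallel+\sinh\mu\,\phi_\perp,\qquad \mathsf s:=\gamma^{-1}\operatorname{Re}p=\gamma^{-1}\big(\phi_0+\cosh\mu\,\phi_\parallel-\sinh\mu\,\xi_\perp\big).$$
Let $q_l$ and $r$ be the corresponding symbols for $Q_l$ and $R$. From now on $p^1$ and $p^2$ are evaluated at $\Theta$.

**Step 1: constraints.** Put $\mathsf w=(\gamma\varsigma)^{-1}$. The operator $S\mathsf wA-A\mathsf wS$ is a quadratic expression in the $\xi$'s with coefficients $O(h/\varsigma^2)$. By (W2) these are $o(\gamma)$. Pairing $P_\phi v$ with $\mathsf wSv$ shows that $\|\mathsf w^{1/2}Sv\|^2$ is negligible, and hence so is $\|\mathsf w^{1/2}Av\|^2$. Thus
$$\|(\gamma/\varsigma)^{1/2}\mathsf sv\|^2\quad\text{and}\quad\|\gamma^{1/2}(\operatorname{Im}p)v\|^2\quad\text{are negligible.}\tag{10}$$
The same argument applies to $Q_l$. Using also the equation for $R$, we find that $\|\gamma^{1/2}\mathsf ev\|^2$ is negligible for each of the *constraints*
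$$\mathsf e\in\{\operatorname{Im}p,\ \mathsf s,\ \operatorname{Im}q_l,\ \gamma^{-1}\operatorname{Re}q_l,\ r,\ \xi_{il}\ (i,l\ge3)\}.$$

**Step 2: the commutator.** We have $([S,A]v,v)\le\|P_\phi v\|^2$. The quadratic form $h^{-1}([S,A]v,v)$ has symbol
$$\mathfrak b=-\phi''(Y,\bar Y)\pm\operatorname{Im}(\bar p^1p^2)\sum R_{il}\xi_{il},$$
with an error $O(h/\varsigma^2)\|\mathbf v\|^2=o(1)\|\mathbf v\|^2$. Here $\phi''$ is the symmetrized matrix of second derivatives along $Z_0,Z_1,Z_2,\partial_W$, and
$$Y=Z_0+\cosh\mu\,Z_\parallel+\iota\sinh\mu\,Z_\perp+\dot W\partial_W,$$
$$\dot W=\sinh\mu\,\phi_\parallel-\cosh\mu\,\xi_\perp+\iota(\sinh\mu\,\xi_\parallel+\cosh\mu\,\phi_\perp).$$

Now $\phi''(Y,\bar Y)=\gamma F''(Y,\bar Y)+\Gamma''|YF|^2$. Comparing $YF$ with $\mathsf s$ gives
$$YF=\mathsf s+\mu\rho^{-2}\mathsf y,\qquad|\mathsf y|\le C(|\xi_\parallel|+|\xi_\perp|+W/\rho),$$
where $\mathsf y$ is affine in $\xi$, with coefficients smooth in $(\vartheta,z,W,\mu)$.

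We use $|YF|^2\le2\mathsf s^2+2\mu^2\rho^{-4}|\mathsf y|^2$; the difference of the two sides is a sum of squares of real affine symbols. The term $\Gamma''\mathsf s^2$ is negligible by (10). So the quadratic form of
$$\mathfrak b'=-\gamma F''(Y,\bar Y)-\frac{2\varkappa\mu^3}W|\mathsf y|^2\pm\operatorname{Im}(\bar p^1p^2)\sum R_{il}\xi_{il}$$
is bounded above by a negligible quantity.

**Step 3: the symbol where the constraints vanish.** We use Lemma 3 and $\phi_i=-2\mu W\rho^{-1}Z_i\rho$. The condition $\mathsf s=0$ gives
$$\xi_\perp=\frac{2\mu W}{\rho\sinh\mu}(1+O(\epsilon)),\qquad \operatorname{Re}\dot W=-\frac{2W}\rho\big(\mu\coth\mu+O(\epsilon)\big).$$
Also $Y\rho=-1+O(\epsilon)+\iota\,O(\epsilon\mu)$, and
$$F''(Y,\bar Y)=6W\rho^{-4}|Y\rho|^2-4\rho^{-3}\operatorname{Re}(\overline{Y\rho}\,\dot W)+O(\epsilon W\rho^{-3}).$$
Since $\mu\coth\mu\ge1$, it follows that
$$-\gamma F''(Y,\bar Y)\ge(2-C\epsilon)\,\mathcal G-C\epsilon\mu^3|\xi_\parallel|/\rho.\tag{11}$$

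Put $\Delta=(1+\lambda^2)\cosh\mu+(1-\lambda^2)\cos\vartheta$. Then
$$\Delta\ge c(\mu^2+\lambda^2+\sin^2\vartheta),\qquad\operatorname{Im}(\bar p^1p^2)=\tfrac12\lambda s^2\Delta\sinh\mu.$$

For the vertical term, $q_l=0$ says that
$$p^2\xi_{1l}-p^1\xi_{2l}=\iota(p^2V_{1l}\phi-p^1V_{2l}\phi).$$
This determines the real numbers $\xi_{1l}$ and $\xi_{2l}$. Multiplying by $\bar p^1$ or $\bar p^2$ and taking imaginary parts gives
$$|\operatorname{Im}(\bar p^1p^2)|\,(|\xi_{1l}|+|\xi_{2l}|)\le\frac{Cs^2}{\epsilon\lambda}\mathcal G=C\lambda^{1/2}\mathcal G.$$
The condition $r=0$ gives $|\xi_{12}|\le CW/(\rho\epsilon\lambda)$. So the whole vertical term is $O(\lambda^{1/2}\mathcal G)$.

It remains to bound $\xi_\parallel$, and this is where the Killing field is used. Let $\tau=(1+\lambda^2)\xi_0-(1-\lambda^2)\xi_1$, which by (8) is the symbol of $-\iota hT$. Eliminating $\xi_0$ by $\operatorname{Im}p=0$ gives
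$$\Delta|\xi_\parallel|\le|\tau|+C(|\sin\vartheta|+\mu^2)W/\rho,$$
and therefore
$$|\xi_\parallel|\le\frac{C|\tau|}{\mu^2+\lambda^2}+\frac{CW}{\rho\sqrt{\mu^2+\lambda^2}}.\tag{12}$$
Insert (12) into (11) and into the bound for $\mathsf y$. By (W3) and (W4), for small $c_0$, large $C_0$ and small $\ell$, we obtain $\mathfrak b'\ge\frac12\mathcal G(3-\omega^2\tau^2)$. Thus
$$\mathfrak b'+\omega^2\mathcal G\tau^2-\mathcal G\ge\tfrac12\mathcal G(1+\omega^2\tau^2)\ge c_\ell\gamma(1+|\xi|^2).\tag{13}$$

**Step 4: conclusion.** Divide the left side of (13) by $\gamma$ and regard it as a Hermitian form in the components of $\mathbf v$. It depends smoothly on $(\vartheta,z,W,\mu,\varkappa\mu^2,\omega)$, which range over a compact set that includes $\mu=0$.

The constraints define a subspace parametrized by the components $v$ and $\xi_\parallel v$. All of them have real coefficients except the one determining $\xi_{12}$, which we estimated in absolute value. So (13) shows that the form is positive definite on this subspace. By compactness, it becomes positive definite everywhere after we add a large multiple of the squares of the constraints.

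Approximate the square root of the resulting matrix by a trigonometric polynomial in $\vartheta$ with smooth coefficients. A shift in $k$ changes the parameters by $O(h/\varsigma^2)=o(1)$. So the associated operator is positive for small $h$. By Steps 1 and 2,
$$\|\mathcal G^{1/2}v\|^2+c_\ell\|\mathbf v\|^2\le\omega^2\|\mathcal G^{1/2}hTv\|^2+\text{negligible}.$$
Finally, $e^{-\phi/h}hTa=(hT+T\phi)v$. An integration by parts gives $\|\mathcal G^{1/2}hTv\|^2\le\|hTa\|_\phi^2+o(1)\|\mathbf v\|^2$. The lemma follows. ∎

## 6. Proof of Theorem 3

Lemma 5 bounds a solution in terms of its time derivative. We iterate it and pay for the derivatives by smoothing in time. The total delay of the smoothing must stay below the depth of the lens.

Put
$$\Lambda=\log(1/\lambda),\qquad\eta=\Lambda^{-3},\qquad\mu_*=\lambda^3,\qquad\mathcal K=(32/\mu_*)^{1/\eta}.$$
Let $a$ and $\sigma$ be given by Lemma 4. The delay of $\sigma$ is $O(\lambda^{1/5}\Lambda^4)$. Write $F_0=(hk+1)/\rho^2$. In this section the exponents in $h^{-C}$ are independent of $h$.

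### 6.1. Reduction to a small exponential rate

**Lemma 6.** *There is a probability measure $\sigma'$ of delay $O(\Lambda^{-1/2})$ such that $a'=\sigma'*a$ and its $Z_i$- and $V_{il}$-derivatives have norm at most $e^{300\mu_*/h}$ on $\{F_0\le100\}$.*

*Proof.* For $r=0,1,\dots$ define $R_r\geq1$ by
$$\mu_*\eta(R_r^{1+\eta}-1)=(1+\eta)rh.$$
Let $I$ be the first index with $\mu_*R_I^\eta>16$. Then $\log R_I+\log(1+Ih)\le C\Lambda^4$. Consider the weights $\phi_r$ given by
$$W_0=1+rh,\qquad\Gamma_r(F)=\mu_*F(F^2+R_r^2)^{\eta/2},$$
and denote their slopes by $\mu_r$. They satisfy
$$\gamma\ge\mu_*\max(F,R_r)^\eta,\qquad\Gamma_r\ge\tfrac12\gamma F,\qquad\varkappa\le\frac{3\eta F^2}{F^2+R_r^2}.$$

On $\{\mu_r\le32\}$ we have $hk\le F\le\mathcal K$. Conditions (W1)–(W4) hold there with $\varsigma=1$ and
$$\omega_r=C\Big(\frac\epsilon{1+rh}+\frac{\sqrt\eta}{\mu_*R_r^{1+\eta}}\Big).$$
Comparing the sum with an integral gives
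$$\sum_{r<I}h\omega_r\le C\epsilon\log(1+Ih)+C\eta^{3/2}\log R_I=O(\Lambda^{-1/2}).\tag{14}$$

The derivative of $\mu_*F(F^2+R^2)^{\eta/2}$ with respect to $R$ is at most $\eta\mu_*R^\eta$. By the choice of $R_r$, we therefore have $\phi_{r+1}\le\phi_r+Ch$ on $\{\mu_r\le32\}$. The factors $\mathcal G$ of consecutive weights differ by at most a factor of two.

Where $\mu_r\ge8$ we have $\phi_r\ge4W$. There $e^{-\phi_r/h}a$ and its first derivatives are exponentially small, by Lemma 4.

Let $\sigma'$ be the convolution of uniform measures with delays $2C_2h\omega_r$, $r<I$, where $C_2$ is fixed below. By (4),
$$\|(hT)^r\sigma'\|\le B_r:=\prod_{i<r}(C_2\omega_i)^{-1}.$$
Let $X_r$ be the left side of the inequality in Lemma 5, for $(hT)^ra'$ and the weight $\phi_r$, with the norms taken over $\{\mu_r\le16\}$.

Apply Lemma 5 to $\chi(\mu_r)(hT)^ra'$, where $\chi=1$ on $[0,16]$ and $\chi=0$ beyond $30$. The field $T$ commutes with $P$, $Q_l$ and $R$. The source term and the errors of Lemma 4 contribute at most $h^{-C}B_r$, because $\phi_r\ge0$. The commutators with $\chi$, and the contribution of $\{\mu_{r+1}>16\}$, lie in $\{\mu_r\ge8\}$ and obey the same bound. Hence, for a suitable constant $C_2$ independent of $\ell$,
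$$X_r\le C_2\omega_rX_{r+1}+h^{-C}B_r,\qquad\text{that is,}\qquad\frac{X_r}{B_r}\le\frac{X_{r+1}}{B_{r+1}}+h^{-C}.$$

The set $\{\mu_I\le16\}$ is empty, so $X_I=0$ and $X_0\le h^{-C}$. On $\{F_0\le100\}$ we have $\mu_0\le16$ and $\phi_0\le200\mu_*$, which gives the stated bound. The bound on the delay is (14). ∎

### 6.2. Reduction to polynomial growth

**Lemma 7.** *There is a probability measure $\sigma''$ of delay $O(\mu_*)$ such that $a''=\sigma''*a'$ and its $Z_i$-derivatives have norm at most $h^{-C}$ on $\{F_0\le9\}$.*

*Proof.* Take $W_0=1$, so that $F=F_0$. Define $\Gamma$ by $\Gamma(0)=0$ and
$$\Gamma'=\mu_*(F-10+\varsigma)^2,\qquad\varsigma=\Big((F-10)^2+\sqrt{h\log(1/h)}\Big)^{1/2}.$$
On $\{F\le100\}$ we have
$$\Gamma''=2\gamma/\varsigma,\qquad\gamma\varsigma^2\ge\tfrac14\mu_*h\log(1/h),\qquad\mu\le C\mu_*\varsigma^2.$$
In particular $\varkappa\mu^2\le C\lambda^6$. So (W1)–(W4) hold with $\omega=1/2$. Moreover, $e^{\Gamma/h}\le h^{-C}$ for $F\le9$, and $\Gamma\ge400\mu_*$ for $F\ge50$.

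Let $\sigma''$ be the convolution of $I=\lceil400\mu_*/h\rceil$ uniform measures, each of delay $2eh$. Then $\|(hT)^r\sigma''\|\le e^{-r}$ for $r\le I$.

Define $X_r$ as before, now for $(hT)^ra''$ on $\{F\le60\}$. Apply Lemma 5 with a cutoff equal to one on $\{F\le60\}$ and supported in $\{F\le90\}$. Lemma 6 controls all terms supported in $\{F\ge50\}$. We get
$$X_r\le X_{r+1}+h^{-C}e^{-r}.$$
Lemma 6 also gives $X_I\le h^{-C}e^{-I+300\mu_*/h}\le1$. Hence $X_0\le h^{-C}$. ∎

### 6.3. Comparison with the true solution

Fix $\ell$ so small that $\sigma_h=\sigma*\sigma'*\sigma''$ has delay at most $1/10$ for all small $h$. Put
$$b_h=\sum_{0\le k\le1/h}a''_k\zeta^k-\sigma_h*\mathcal U.$$
Consider $Pb_h$ on $\{\rho>1/2\}$. By Lemmas 4 and 7, it is exponentially small apart from the two modes $1/h$ and $1/h+1$, which are $O(h^{-C})$.

For real $\vartheta$, the operator $P$ is a real vector field. Its flow $\Phi_r$ moves along a light ray and transports the frame in parallel. By Lemma 3, $P\rho\le-1/2$ on $\Omega$.

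Let $\chi$ be smooth and compactly supported in $(\Omega\cap\{\rho>3/4\})\times S^1$. Put $\tilde\chi=\int_0^1\chi\circ\Phi_r\,dr$. Suppose that a point of $\{t\ge\psi\}$ is carried into $\operatorname{supp}\chi$ at time $r\in[0,1]$. By (3), the orbit in between stays in $\{t-\psi>-\delta\}$. Following it backwards, we see that it stays in $\Omega$ and that $\rho\ge3/4+r/2$ at the initial point. Since $\rho\le1$ there, $r\le1/2$.

It follows that on $\{t\ge\psi\}$ the function $\tilde\chi$ is supported in $\{\rho\ge3/4\}$ and satisfies $P\tilde\chi=-\chi$. Its Fourier coefficients in $\vartheta$ decay rapidly, so
$$\int b_h\,\chi=\int(Pb_h)\,\tilde\chi\longrightarrow0\qquad(h\to0).$$

Let $\sigma_0$ be a weak limit of a subsequence of $\sigma_h$. It is a probability measure of delay at most $1/10$. Since $a''$ has no negative modes, $\sigma_0*\mathcal U_k=0$ on $\{\rho>3/4\}$ for every $k<0$.

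Titchmarsh's theorem states that, for non-zero measures with supports bounded below, the infimum of the support is additive under convolution. We apply it for each fixed frame. As $T\rho=-1$, it gives
$$\mathcal U_k=0\quad\text{on }\{\rho>9/10\},\qquad k<0.$$

The function $w^{m-1}u(\theta)$ is real and has no modes below $1-m$. Hence it is a trigonometric polynomial in $\vartheta$ of degree at most $m-1$. Since
$$(\cos\tfrac\theta2,\ \sin\tfrac\theta2)=w^{-1/2}(\cos\tfrac\vartheta2,\ \lambda\sin\tfrac\vartheta2),$$
the function $u(\theta)$ is a trigonometric polynomial in $\theta$ of degree at most $m-1$.

### 6.4. End of the proof

By Lemma 3, the last conclusion holds for all $(t,x)$ near $(0,x_0)$ and for an open set of great circles. Extend the even and odd parts of $u(t,x,\cdot)$ homogeneously, with degree $m-1$ or $m-2$ according to parity. Each extension is a homogeneous polynomial on every plane of an open family.

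In an affine chart, each extension is then a polynomial of at most its degree of homogeneity along every line of an open family. Its derivatives of the next order vanish in an open set of directions, and so they vanish. Thus on a fixed small cap of directions, $u$ equals a function $\tilde u$ of degree at most $m-1$. The coefficients of $\tilde u$ are smooth and vanish for $t<\psi$.

The function $X(u-\tilde u)$ has degree at most $m$ and vanishes on the cap, so it is zero. Hence $u-\tilde u$ is constant along light rays near $(0,x_0)$, and it vanishes for $t<\psi$. By (2) and compactness of the sphere, every light ray through a point sufficiently close to $(0,x_0)$ reaches $\{t<\psi\}$ within this neighbourhood. Therefore $u=\tilde u$ near $(0,x_0)$. ∎

## 7. Proof of Theorems 1 and 2

Injectivity modulo (1) is conformally invariant [FIO, Section 2.2], so we may take $\bar g=-dt^2+g$. In Theorem 1, global hyperbolicity then implies that $(N,g)$ is complete. In Theorem 2, embed $(M,g)$ in a closed connected manifold $(N,g)$ of the same dimension, and extend $\alpha$ by zero.

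Put $f(t,x,v)=\alpha((t,x),(1,v))$, which has degree at most $m$. Define
$$u(t,x,v)=\int_{-\infty}^0f\big(t+r,\gamma_{x,v}(r),\dot\gamma_{x,v}(r)\big)\,dr ,$$
where $\gamma_{x,v}$ is the geodesic with initial data $(x,v)$. Then $u$ is smooth and $Xu=f$.

Since $\mathcal L\alpha=0$, the function $u$ can be non-zero only on light ray segments joining two points of $\operatorname{supp}\alpha$. So $u$ is compactly supported. In Theorem 2 it also vanishes outside $\mathcal M$, because the integral over each maximal segment in $\mathcal M$ is zero.

Let $u'$ be obtained from $u$ by removing, in each fibre, the spherical harmonics of degree at most $m-1$. Then $Xu'$ has degree at most $m$. Let $K\subset\mathbb R\times N$ be the projection of $\operatorname{supp}u'$. It is compact, and in both theorems its projection to $N$ is a proper subset.

Suppose that $K\neq\emptyset$. By Lemma 1 and Theorem 3, $u'$ has degree at most $m-1$ near some point of $K$. Then $u'=0$ near that point, a contradiction.

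Thus $u$ has degree at most $m-1$. Completing its homogeneous parts with powers of $dt$, we write $u=T((t,x),(1,v))$ for a smooth symmetric tensor $T$ of rank $m-1$. The support of $T$ is the projection of the support of $u$.

The equation $Xu=f$ says that $\alpha-\bar d^sT$ vanishes on null vectors. Divide this tensor by $-dt^2+g$, as a polynomial in $dt$. The remainder is affine in $dt$ and vanishes at $dt=\pm|v|$, so it is zero. Hence $\alpha-\bar d^sT=U\bar g$, with $U$ smooth and compactly supported. In Theorem 2 both $T$ and $U$ are supported in $\mathcal M$, so they vanish on its boundary. ∎
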